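# Optimal decay of periodic entropy solutions of the isentropic Euler equations for large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the long-time behavior of periodic solutions of the isentropic Euler equations in one dimension, without friction or viscosity. We show that every bounded entropy solution approaches its mean at the rate $1/t$ in $L^2$, for every adiabatic exponent $\gamma>1$. The data may be large and may contain vacuum, and no bound on the total variation is needed. The constant depends only on the exponent, the mean and the $L^\infty$ bound, and in this uniform sense the rate is optimal. The proof uses a modified relative energy, whose correction terms pair the antiderivative of one entropy with another entropy. The same decay holds for genuinely nonlinear systems of two conservation laws with a convex entropy. To the best of our knowledge, this is the first decay rate for general bounded periodic entropy solutions of these systems.

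## 1. Introduction

The isentropic Euler equations describe a compressible gas without viscosity, for example in a pipe. For $\gamma=2$ they are the shallow water equations. Smooth solutions conserve energy. A periodic wave nevertheless dies out, because it steepens into shocks and shocks dissipate energy. We ask how fast this happens.

For data of small oscillation, Glimm and Lax [11] constructed solutions that decay like $1/t$. For large data, bounded entropy solutions exist by compensated compactness. However, they may contain vacuum, and they are not known to be unique or of bounded variation. Chen and Frid [3] proved that they converge to their mean. That proof uses compactness and gives no rate, which leaves open whether the Glimm–Lax rate persists for large data.

Our main result, Corollary 15, answers this question in $L^2$. Every bounded entropy solution with period $\ell$ is within $C\ell/t$ of its mean, in the root mean square over a period. Proposition 16 shows that this estimate cannot be improved, and Theorem 17 extends it to other systems of two conservation laws.

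The proof builds on the modified relative energy of Chaumet and Giesselmann [2] and of Giesselmann, Gugat and Kunkel [10]. They study observers in which a nudging term damps the velocity error only. In [2], dissipation of the density error is recovered by adding to the relative energy a small multiple of the product of the velocity error with the antiderivative of the density error. In our problem there is no damping term. We therefore form such products for many pairs of entropies, and we choose the pairs so that the time derivative of the sum controls the fourth power of the distance to the mean.

Section 2 reviews related work. Section 3 introduces the equations and the known results we use. Section 4 constructs the correction functional and estimates its time derivative. Section 5 proves the decay estimate, and Section 6 treats optimality and general systems.

## 2. Related Work

For a scalar law with uniformly convex flux, the rate $1/t$ goes back to Lax [15]. For genuinely nonlinear systems of two equations, [11] bounds the total variation per period by $C/t$. This concerns solutions obtained from Glimm's scheme for data of small oscillation; see also [1]. Dafermos [4] describes the asymptotic profile of periodic BV solutions of small oscillation. These results give finer information than ours, but do not cover large data or general $L^\infty$ solutions. For such solutions, the closest result is the convergence without rate in [3]. We use its scaling argument in Lemma 4.

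In the presence of damping, correcting an energy by a cross term is a classical technique [9, 23]. It has also been applied to bounded entropy solutions of the Euler equations with friction [19]. In these works, as in [2, 10], the decay is exponential and is caused by the damping term.

The product of an entropy with the antiderivative of another entropy is a quantitative form of the div-curl lemma. It is known as Varadhan's interaction functional [21]. It gives regularity estimates for scalar laws [12, 14], and Golse [13] applied it to the regularity of isentropic flows away from vacuum. Talamini [20] uses a kinetic formulation to obtain a dispersive estimate for vanishing viscosity solutions of $2\times2$ systems on the line. We take the interaction identity, Lemma 7, from this line of work. Our treatment of large amplitudes uses the singularities of the entropy kernel at the ends of its support, an idea from [17].

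Two points are specific to the present argument. First, we construct a combination of entropies that is coercive with the exact exponent four on the whole state space, including vacuum. Second, periodicity produces products of spatial averages which are as large as the coercive term and have no sign. We cancel them with a multiple of the functional from [2].

## 3. Problem Outline and Summary of Previous Results

Let $\gamma>1$ and $\theta=(\gamma-1)/2$. We consider
$$
\partial_t\rho+\partial_x m=0,\qquad \partial_t m+\partial_x\Big(\frac{m^2}{\rho}+p(\rho)\Big)=0,\qquad p(\rho)=\frac{\theta^2}{\gamma}\rho^\gamma, \tag{3.1}
$$
for $t>0$ and $x\in\mathbb T=\mathbb R/\mathbb Z$. The constant in the pressure law is a normalization. We write $U=(\rho,m)$ and $v=m/\rho$, and denote the average over $\mathbb T$ by $\langle\cdot\rangle$. The Riemann invariants and characteristic speeds are
$$
w=v+\rho^\theta,\qquad z=v-\rho^\theta,\qquad \lambda_\pm=v\pm\theta\rho^\theta .
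$$
In the coordinates $(w,z)$ we have $\partial_w\lambda_+=\partial_z\lambda_-=(1+\theta)/2>0$. An entropy pair $(\eta,q)$ satisfies
$$
q_w=\lambda_+\eta_w,\qquad q_z=\lambda_-\eta_z, \tag{3.2}
$$
and therefore
$$
(\lambda_+-\lambda_-)\,\eta_{wz}=(\partial_w\lambda_-)\,\eta_z-(\partial_z\lambda_+)\,\eta_w . \tag{3.3}
$$

Set $\Lambda=(1-\theta)/(2\theta)>-1/2$. Let $\chi(U,\xi)=c_\gamma(w-\xi)^\Lambda(\xi-z)^\Lambda$ for $z<\xi<w$ and $\chi=0$ otherwise, where $c_\gamma$ is chosen so that $\int\chi\,d\xi=\rho$. Each smooth function $\psi$ generates an entropy pair [18]
$$
\eta^\psi=\int\chi\,\psi\,d\xi,\qquad q^\psi=\int\big(\theta\xi+(1-\theta)v\big)\,\chi\,\psi\,d\xi. \tag{3.4}
$$
The choices $\psi=1,\ \xi,\ \xi^2/2$ give the mass, the momentum and the energy $E=m^2/(2\rho)+p/(\gamma-1)$. We call a pair *admissible* if it is generated by a smooth $\psi$ with bounded second derivative.

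For $M>0$, let
$$
K=\{(\rho,m):\ \rho\ge0,\ |m|+\rho^{1+\theta}\le M\rho\}.
$$
This is a compact convex set, and the vacuum is its point $U=0$. Admissible pairs are continuous on $K$, vanish at the vacuum and are smooth where $\rho>0$.

**Definition 1.** A measurable function $U$ with values in $K$ is an *entropy solution* if $\partial_t\eta^\psi(U)+\partial_xq^\psi(U)\le0$ in distributions for every smooth convex $\psi$.

The choices $\psi=\pm1$ and $\psi=\pm\xi$ show that $U$ solves (3.1). We use the following known results.

**Theorem 2** (Existence and compactness [6, 8, 17, 18]). *Let $\gamma>1$.*

*(a) For all periodic initial data with values in $K$ there is a periodic entropy solution with values in $K$. It satisfies the entropy inequalities up to the initial time.*

*(b) Every sequence of entropy solutions on $(0,\infty)\times\mathbb R$ with values in $K$ is precompact in $L^1_{\rm loc}$.*

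We work under two assumptions.

**(A1)** $U$ is an entropy solution on $(0,\infty)\times\mathbb T$ with values in $K$.

**(A2)** Its mean $\widehat U=\langle U(t)\rangle$, which is constant in time, lies in the interior of $K$.

Assumption (A2) is no restriction. If $\widehat\rho=0$, then $U\equiv0$, and otherwise we can enlarge $M$.

Hats denote values at $\widehat U$. We set
$$
r=|U-\widehat U|,\qquad \tilde\eta=\eta-\eta(\widehat U),\qquad \tilde q=q-q(\widehat U),
$$
and write $O_k$ for a function on $K$ that is bounded by $Cr^k$. Constants depend only on $\gamma$, $M$, $\widehat U$ and the entropy pairs under consideration. They never depend on the solution or on time.

The relative energy is
$$
\mathcal H(t)=\big\langle E(U)-E(\widehat U)-E'(\widehat U)(U-\widehat U)\big\rangle .
$$
For an admissible pair, let $\mu_\eta=-\partial_t\eta(U)-\partial_xq(U)$, and let $\mu=\mu_E\ge0$. Functions of time that are locally of bounded variation are always taken right-continuous.

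**Lemma 3** (Relative energy and entropy production). *The function $\mathcal H$ is nonincreasing, with $\mathcal H'=-\langle\mu\rangle$, and*
$$
c\,\langle r^2\rangle\le\mathcal H\le C\langle r^2\rangle\quad\text{for a.e. }t. \tag{3.5}
$$
*For every admissible pair, $\mu_\eta$ is a measure with $|\mu_\eta|\le C\mu$.*

*Proof.* The identity for $\mathcal H'$ follows by integrating the energy balance over $\mathbb T$. With $P=p/(\gamma-1)$, the integrand of $\mathcal H$ equals
$$
\tfrac12\rho(v-\widehat v)^2+P(\rho)-P(\widehat\rho)-P'(\widehat\rho)(\rho-\widehat\rho).
$$
It is continuous on $K$, is positive except at $\widehat U$, and has a positive definite Hessian there. This gives (3.5). The last claim follows from Definition 1, applied to the convex functions $\|\psi''\|_\infty\xi^2/2\pm\psi$. ∎

The next lemma is a uniform version of the result of Chen and Frid [3], with the same proof.

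**Lemma 4** (Decay without rate). *For every $h>0$ there is a time $T$ such that $\mathcal H(T)\le h$ for all solutions satisfying (A1)–(A2).*

*Proof.* Otherwise, there are solutions $U_n$ with relative energy larger than $h$ on $(0,n]$. The functions $V_n(t,x)=U_n(nt,nx)$ are entropy solutions with mean $\widehat U$ on every interval of length $1/n$. Hence they converge weakly to $\widehat U$, and strongly by Theorem 2(b). This contradicts $\int_0^1\int_0^1|V_n-\widehat U|^2\ge ch$, which follows from (3.5). ∎

## 4. Construction of the Modified Relative Energy

This section prepares the proof of the following estimate.

**Corollary 15.** *Let $U$ be an entropy solution with period $\ell$, values in $K$ and mean $\widehat U$ in the interior of $K$. There is a constant $C=C(\gamma,M,\widehat U)$ such that, for $1\le p\le2$ and a.e. $t>0$,*
$$
\Big(\frac1\ell\int_0^\ell|U(t,x)-\widehat U|^p\,dx\Big)^{1/p}\le\frac{C\ell}{\ell+t}.
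$$

We first describe the strategy. The dissipation $\langle\mu\rangle$ vanishes as long as the solution is smooth, so it cannot control $\mathcal H$ by itself. A wave of amplitude $\varepsilon$ needs a time of order $1/\varepsilon$ to form a shock. We therefore look for a functional of size $\varepsilon^3$ that grows at the rate $\varepsilon^4$. Set
$$
\mathcal R(s,t)=\mathcal H(s)^{1/2}\big(\mathcal H(s)-\mathcal H(t)\big),\qquad 0<s<t .
$$
We will construct a functional $\mathcal G$ with the following properties.

**(R1)** $|\mathcal G|\le C\mathcal H^{3/2}$.

**(R2)** There is $h_0>0$ such that, whenever $\mathcal H(s)\le h_0$ and $t>s$,
$$
\mathcal G(t)-\mathcal G(s)\ge c\int_s^t\langle r^4\rangle\,d\tau-C\mathcal R(s,t).
$$

The modified relative energy is then $\mathcal H^{3/2}-\delta\mathcal G$ for a small $\delta>0$.

### 4.1. Entropies with prescribed derivatives

**Lemma 5** (Prescribed derivatives). *The eight numbers*
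$$
\eta^\psi,\quad q^\psi,\quad \partial_w^j\eta^\psi,\quad \partial_z^j\eta^\psi\qquad(j=1,2,3),
$$
*evaluated at $\widehat U$, can be prescribed arbitrarily by choosing $\psi\in C_c^\infty(\mathbb R)$.*

*Proof.* We show that these linear functionals of $\psi$ are independent. Suppose that a linear combination vanishes, and that $j\ge1$ is the largest index for which $\partial_w^j\eta^\psi$ has a nonzero coefficient.

The function $y_+^\Lambda$ is not a polynomial on $\mathbb R$, so its $j$-th distributional derivative is nonzero. Hence there is $\varphi\in C_c^\infty(\mathbb R)$ with
$$
J=\int_0^\infty y^\Lambda\varphi^{(j)}(-y)\,dy\ne0 .
$$
Take $\psi(\xi)=\varphi((\xi-\widehat w)/\varepsilon)$. For small $\varepsilon$ and $(w,z)$ near $(\widehat w,\widehat z)$, the substitution $\xi=w-\varepsilon y$ gives
$$
\eta^\psi=c_\gamma\varepsilon^{\Lambda+1}\int_0^\infty y^\Lambda(w-z-\varepsilon y)^\Lambda\,\varphi\Big(\frac{w-\widehat w}{\varepsilon}-y\Big)\,dy .
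$$
At $\widehat U$ we obtain
$$
\partial_w^j\eta^\psi=c_\gamma(\widehat w-\widehat z)^\Lambda\varepsilon^{\Lambda+1-j}\big(J+o(1)\big).
$$
All other functionals in the combination are $O(\varepsilon^{\Lambda+2-j})$, which is a contradiction. Concentrating $\psi$ at $\widehat z$ removes the $z$-derivatives in the same way. The remaining two functionals are independent, because $\chi(\widehat U,\xi)$ and $\xi\chi(\widehat U,\xi)$ are. ∎

**Definition 6.** For two admissible pairs, let
$$
\Delta[\eta_1,\eta_2]=\tilde\eta_1\tilde q_2-\tilde\eta_2\tilde q_1 .
$$
A pair is *flat* if $\eta_w=\eta_z=\eta_{ww}=\eta_{zz}=0$ at $\widehat U$. A *flat form* is a finite linear combination of functions $\Delta[\eta_1,\eta_2]$ in which both pairs are flat.

By (3.2) and (3.3), a flat pair satisfies $\tilde\eta=O_3$ and $\tilde q=O_3$. Hence every flat form is $O_6$.

### 4.2. Time derivative of the cross terms

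Let $Ig$ be the periodic antiderivative of $g-\langle g\rangle$ with zero mean. The operator $I$ is skew-adjoint and satisfies $\|Ig\|_\infty\le2\|g\|_1$. We define
$$
\mathcal G[\eta_1,\eta_2](t)=\big\langle\, (I\tilde\eta_1(U))\;\tilde\eta_2(U)\big\rangle .
$$
Then
$$
|\mathcal G[\eta_1,\eta_2]|\le2\langle|\tilde\eta_1|\rangle\langle|\tilde\eta_2|\rangle. \tag{4.1}
$$

**Lemma 7** (Time derivative of $\mathcal G[\eta_1,\eta_2]$). *For admissible pairs, $\mathcal G=\mathcal G[\eta_1,\eta_2]$ is locally of bounded variation, and*
$$
\Big|\mathcal G(t)-\mathcal G(s)-\int_s^t\Gamma\,d\tau\Big|\le C\mathcal R(s,t),
$$
*where*
$$
\Gamma=\langle\Delta[\eta_1,\eta_2]\rangle-\langle\tilde\eta_1\rangle\langle\tilde q_2\rangle+\langle\tilde\eta_2\rangle\langle\tilde q_1\rangle. \tag{4.2}
$$
*If $\mu_{\eta_1}=\mu_{\eta_2}=0$, then $\mathcal G$ is Lipschitz and $\mathcal G'=\Gamma$.*

*Proof.* We mollify the equations $\partial_t\tilde\eta_j+\partial_x\tilde q_j=-\mu_{\eta_j}$ in $(t,x)$ with a nonnegative kernel of width $\varepsilon$. Let $\mathcal G^\varepsilon$ and $\Gamma^\varepsilon$ be formed from the mollified functions. Using $I\partial_xg=g-\langle g\rangle$ and the skew-adjointness of $I$, we get
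$$
(\mathcal G^\varepsilon)'=\Gamma^\varepsilon+\langle\mu_{\eta_1}^\varepsilon\, I\tilde\eta_2^\varepsilon\rangle-\langle\mu_{\eta_2}^\varepsilon\, I\tilde\eta_1^\varepsilon\rangle .
$$
Since $\tilde\eta_j=O_1$ and $\mathcal H$ is nonincreasing, we have $\|I\tilde\eta_j^\varepsilon\|_\infty\le C\mathcal H(s)^{1/2}$ at times larger than $s+\varepsilon$. By Lemma 3, the last two terms are then bounded by $C\mathcal H(s)^{1/2}\langle\mu^\varepsilon\rangle$.

As $\varepsilon\to0$, the functions $\mathcal G^\varepsilon$ and $\Gamma^\varepsilon$ converge in $L^1_{\rm loc}$. Thus
$$
|\mathcal G'-\Gamma|\le-C\mathcal H(s)^{1/2}\mathcal H'
$$
as measures on $(s,\infty)$. Integration over $(s,t]$ gives the estimate. If both entropy productions vanish, so do the error terms. ∎

### 4.3. Small amplitudes

Let $a$ and $b$ be the linearizations of $w-\widehat w$ and $z-\widehat z$ at $\widehat U$. They are linear functions of $U-\widehat U$. In particular, they are entropies without entropy production, and
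$$
\langle a\rangle=\langle b\rangle=0,\qquad c\,r^2\le a^2+b^2\le Cr^2 .
$$
We abbreviate
$$
A=\partial_w\lambda_+(\widehat U)>0,\qquad B=\partial_z\lambda_+(\widehat U),\qquad D=\widehat\lambda_+-\widehat\lambda_-\neq0 .
$$
By Lemma 5, there are admissible entropies $\eta_1,\eta_2$ such that, at $\widehat U$,
$$
\begin{aligned}
&\partial_w\eta_1=1, &&\partial_z\eta_1=\partial_z^2\eta_1=0,\\
&\partial_w^2\eta_2=2, &&\partial_w\eta_2=\partial_z\eta_2=\partial_z^2\eta_2=\partial_z^3\eta_2=0 .
\end{aligned}
$$
We set $\Delta_+=\Delta[\eta_1,\eta_2]$ and $j_i=\tilde q_i-\widehat\lambda_+\tilde\eta_i$. Replacing $\tilde q_i$ by $j_i$ changes neither $\Delta_+$ nor the expression (4.2).

**Lemma 8** (Expansion at the mean state). *On $K$ we have*
$$
\begin{aligned}
\tilde\eta_1&=a+O_2, & j_1&=\tfrac12Aa^2+Bab+O_3,\\
\tilde\eta_2&=a^2+O_3, & j_2&=\tfrac23Aa^3+Ba^2b+O_4,
\end{aligned}
$$
*and consequently $\Delta_+=\frac16Aa^4+O_5$.*

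*Proof.* All these functions are bounded, so it suffices to work near $\widehat U$. There, exchanging $(a,b)$ and $(w-\widehat w,z-\widehat z)$ only affects the remainders. By (3.3), $\partial_{wz}\eta_2(\widehat U)=0$. This gives the expansions of $\tilde\eta_1$ and $\tilde\eta_2$.

By (3.2),
$$
\partial_wj_i=(Aa+Bb+O_2)\,\partial_w\eta_i,\qquad \partial_zj_i=(\lambda_--\widehat\lambda_+)\,\partial_z\eta_i .
$$
On the line $w=\widehat w$, the second equation gives $j_1=O_3$ and $j_2=O_4$. We integrate the first equation in $w$, starting from this line and using $\partial_w\eta_1=1+O_1$ and $\partial_w\eta_2=2a+O_2$. This gives the expansions of $j_1$ and $j_2$. In $\Delta_+=\tilde\eta_1j_2-\tilde\eta_2j_1$, the two terms $Ba^3b$ cancel. ∎

The averages in (4.2) are also of fourth order, and one of them has no sign. We remove it with $\mathcal G_0=\mathcal G[a,b]$. This is a multiple of $\langle (I\rho)(m-\widehat m)\rangle$, the analogue of the functional in [2]. Let
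$$
y(t)=\langle\tilde\eta_2(U)\rangle,\qquad \mathcal G_+=\mathcal G[\eta_1,\eta_2]+\frac BD\,y\,\mathcal G_0 .
$$

**Lemma 9** (Estimate for $\mathcal G_+$). *We have $|\mathcal G_+|\le C\mathcal H^{3/2}$ and*
$$
\mathcal G_+(t)-\mathcal G_+(s)\ge\int_s^t\Big(\langle\Delta_+\rangle-C\mathcal H\langle r^3\rangle\Big)d\tau-C\mathcal R(s,t).
$$

*Proof.* By (4.1), (3.5) and Lemma 8,
$$
|\mathcal G[\eta_1,\eta_2]|\le C\mathcal H^{3/2},\qquad |\mathcal G_0|+|y|\le C\mathcal H .
$$
Since $\mathcal H$ is bounded, the first claim follows.

Next, we estimate the averages in (4.2). Because $\langle a\rangle=0$, we have $|\langle\tilde\eta_1\rangle|\le C\mathcal H$. Moreover,
$$
|\langle j_2\rangle|\le C\langle r^3\rangle,\qquad |y-\langle a^2\rangle|\le C\langle r^3\rangle .
$$
Inserting the expansion of $j_1$ gives
$$
\Gamma\ge\langle\Delta_+\rangle+\tfrac12A\langle a^2\rangle^2+By\langle ab\rangle-C\mathcal H\langle r^3\rangle. \tag{4.3}
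$$

The fluxes of $a$ and $b$ are $\widehat\lambda_+a+O_2$ and $\widehat\lambda_-b+O_2$. Lemma 7 therefore shows that $\mathcal G_0$ is Lipschitz, with
$$
\big|\mathcal G_0'+D\langle ab\rangle\big|\le C\langle r^3\rangle .
$$
By Lemma 3, $|y'|\le-C\mathcal H'$ as measures. The product rule gives
$$
\frac BD\big[y\mathcal G_0\big]_s^t\ge\int_s^t\Big(-By\langle ab\rangle-C\mathcal H\langle r^3\rangle\Big)d\tau-C\mathcal H(s)\big(\mathcal H(s)-\mathcal H(t)\big).
$$
The last term is bounded in absolute value by $C\mathcal R(s,t)$. We add this inequality to the estimate of Lemma 7 and use (4.3). The terms $By\langle ab\rangle$ cancel, and we drop $\frac12A\langle a^2\rangle^2\ge0$. ∎

We have not used the sign of $D$. Exchanging the roles of $(w,\lambda_+)$ and $(z,\lambda_-)$ thus gives a functional $\mathcal G_-$ and a function $\Delta_-$ that also satisfy Lemma 9, with
$$
\Delta_-=\tfrac16\,\partial_z\lambda_-(\widehat U)\,b^4+O_5 .
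$$

### 4.4. Large amplitudes

The sum $\Delta_++\Delta_-$ is coercive near $\widehat U$. However, a solution with small relative energy can still take values far from $\widehat U$ on a small set. We control these values by flat forms.

**Lemma 10** (Positivity away from the mean state). *Let $K'\subset K$ be a compact set that contains neither $\widehat U$ nor the vacuum. There is a constant $C'>0$ such that, for every $R>0$, some flat form $\Delta$ satisfies*
$$
\Delta\ge-C'r^4\ \text{ on }K,\qquad \Delta\ge R\ \text{ on }K' .
$$

*Proof.* We begin by choosing oscillating entropies. For $U\in K'$, at least one of the numbers $z<w$ lies outside $\{\widehat z,\widehat w\}$. By compactness, there is a real function $\omega\in C_c^\infty(\mathbb R\setminus\{\widehat z,\widehat w\})$ such that, for each $U\in K'$, we have $\omega=1$ near $w$ or near $z$. Let $\mathcal N\subset K\setminus\{0\}$ be a closed ball around $\widehat U$ on which both $w$ and $z$ avoid the support of $\omega$.

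For $k\ge1$, let $(F_k,Q_k)$ be the complex pair generated by $\psi_k=\omega(\xi)e^{ik\xi}$. These pairs are bounded on $K$, uniformly in $k$. By (3.4),
$$
Q_k=-i\theta\,\partial_kF_k+(1-\theta)vF_k ,
$$
and hence
$$
\operatorname{Im}\big(\overline{F_k}\,Q_k\big)=-\frac\theta2\,\partial_k|F_k|^2. \tag{4.4}
$$

Next, we make these pairs flat. The function $\omega(\xi)\chi(U,\xi)$ is smooth on $\mathcal N\times\mathbb R$. Integration by parts in $\xi$ shows that, for every $N$,
$$
\|F_k\|_{C^3(\mathcal N)}+\|Q_k\|_{C^3(\mathcal N)}\le C_Nk^{-N}.
$$
Let $l_1,\dots,l_6$ be the functionals of $\psi$ given by $\eta,q,\eta_w,\eta_z,\eta_{ww},\eta_{zz}$ at $\widehat U$. By Lemma 5, there are real $\varphi_j\in C_c^\infty(\mathbb R)$ with $l_i(\varphi_j)=\delta_{ij}$. The real and imaginary parts of
$$
\psi_k-\sum_{i=1}^6l_i(\psi_k)\varphi_i
$$
generate flat pairs that vanish at $\widehat U$. Let $\Delta_k$ be their form from Definition 6. Since $|l_i(\psi_k)|\le C_Nk^{-N}$, Taylor's theorem and (4.4) give
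$$
|\Delta_k|\le C_Nk^{-N}r^4\ \text{ on }\mathcal N,\qquad
\Big|\Delta_k+\frac\theta2\partial_k|F_k|^2\Big|\le C_Nk^{-N}\ \text{ on }K. \tag{4.5}
$$

We now use the singularity of the kernel. Fix an integer $n\ge\Lambda+2$ and set
$$
\Phi_L(U)=\int_1^Lk^{2n}|F_k(U)|^2\,dk .
$$
For $U\in K'$, the real function $\omega\chi(U,\cdot)$ is not of class $C^{n-1}$, because of its behavior at $w$ or at $z$. Thus it is not in $H^n(\mathbb R)$. Its Fourier transform is $k\mapsto F_k(U)$, which is bounded and has even modulus. It follows that $\Phi_L(U)$ increases to infinity as $L\to\infty$. Each $\Phi_L$ is continuous, so the divergence is uniform on $K'$.

Finally, we integrate over the frequencies. Given $L>1$, let
$$
g(k)=\int_1^{\min(k,L)}\kappa^{2n}\,d\kappa\le k^{2n+1}.
$$
The map $U\mapsto\chi(U,\cdot)$ is continuous from $K$ to $L^1(\mathbb R)$, so its image is compact. By the Riemann–Lebesgue lemma, $F_k\to0$ uniformly on $K$. Choose $L'\ge L$ with $g(L)\sup_K|F_{L'}|^2\le1$, and put
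$$
\Delta^*=\int_1^{L'}g(k)\,\Delta_k\,dk .
$$
Integration by parts gives
$$
-\int_1^{L'}g\,\partial_k|F_k|^2\,dk=\Phi_L-g(L)|F_{L'}|^2\ge\Phi_L-1 .
$$
Using (4.5) with $N=2n+3$, we obtain
$$
|\Delta^*|\le Cr^4\ \text{ on }\mathcal N,\qquad \Delta^*\ge\frac\theta2\Phi_L-C\ \text{ on }K,
$$
where $C$ is independent of $L$ and $L'$. Outside $\mathcal N$, the function $r$ is bounded from below. Hence $\Delta^*\ge-Cr^4$ on all of $K$, again with $C$ independent of $L$.

The map $k\mapsto\Delta_k/r^4$ is continuous in the supremum norm on $K\setminus\{\widehat U\}$. We can therefore replace the integral by a Riemann sum, at the cost of an error of at most $r^4$. This sum is a flat form, and it has the required properties if $L$ is large enough. ∎

**Lemma 11** (Coercivity on the whole state space). *There are a flat form $\Delta_\flat$ and a constant $c>0$ such that*
$$
\Delta_++\Delta_-+\Delta_\flat\ge c\,r^4\quad\text{on }K .
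$$

*Proof.* By Lemma 5, there are two flat pairs whose values $(\eta,q)$ at $\widehat U$ are $(1,0)$ and $(0,1)$. Both pairs vanish at the vacuum, so their form equals $1$ there. Adding a multiple of this form to $\Delta_++\Delta_-$, we obtain a continuous function $\Delta_1$ on $K$ that is positive at the vacuum.

Flat forms are $O_6$. Hence Lemma 8 and its counterpart for $\Delta_-$ show that, for some $c>0$, we have $\Delta_1\ge2cr^4$ on a relatively open set $\mathcal O\subset K$ containing $\widehat U$ and the vacuum.

Apply Lemma 10 to $K'=K\setminus\mathcal O$ and consider $\Delta_1+(c/C')\Delta$. On $\mathcal O$, this function is at least $cr^4$, whatever the value of $R$. On $K'$ it is at least $\min_K\Delta_1+cR/C'$, which exceeds $c\max_Kr^4$ for large $R$. ∎

### 4.5. The correction functional

Write $\Delta_\flat=\sum_ic_i\Delta[\eta_1^i,\eta_2^i]$ with flat pairs, and define
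$$
\mathcal G=\mathcal G_++\mathcal G_-+\sum_ic_i\,\mathcal G[\eta_1^i,\eta_2^i].
$$
We collect the preceding estimates in the following result.

**Theorem 12** (Estimate for $\mathcal G$). *Under (A1)–(A2), the functional $\mathcal G$ satisfies (R1) and (R2).*

*Proof.* For two flat pairs, both $\mathcal G[\eta_1,\eta_2]$ and the products of averages in (4.2) are bounded by
$$
C\langle r^3\rangle^2\le C\mathcal H\langle r^3\rangle\le C\mathcal H^2 .
$$
Together with Lemma 9, this proves (R1). Lemmas 7, 9 and 11 give
$$
\mathcal G(t)-\mathcal G(s)\ge\int_s^t\Big(c\langle r^4\rangle-C\mathcal H\langle r^3\rangle\Big)d\tau-C\mathcal R(s,t).
$$
By (3.5) and the Cauchy–Schwarz inequality,
$$
\mathcal H\le C\langle r^4\rangle^{1/2},\qquad \langle r^3\rangle\le C\mathcal H^{1/2}\langle r^4\rangle^{1/2}. \tag{4.6}
$$
Thus $\mathcal H\langle r^3\rangle\le C\mathcal H(s)^{1/2}\langle r^4\rangle$ on $(s,t)$. If $\mathcal H(s)\le h_0$ with $h_0$ small, this term is absorbed, and (R2) follows. ∎

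## 5. Uniform Decay Result

It remains to choose $\delta$ and to integrate a differential inequality.

**Lemma 13** (Decay of the modified relative energy). *For sufficiently small $\delta>0$, the functional $\mathcal L=\mathcal H^{3/2}-\delta\mathcal G$ satisfies*
$$
\tfrac12\mathcal H^{3/2}\le\mathcal L\le\tfrac32\mathcal H^{3/2}.
$$
*If $\mathcal H(s)\le h_0$ and $t>s$, then*
$$
\mathcal L(t)+c\int_s^t\langle r^4\rangle\,d\tau\le\mathcal L(s). \tag{5.1}
$$

*Proof.* The equivalence follows from (R1). Since $\mathcal H(t)\le\mathcal H(s)$, we have
$$
\mathcal R(s,t)\le\mathcal H(s)^{3/2}-\mathcal H(t)^{3/2}.
$$
Hence (R2) gives
$$
\mathcal L(t)-\mathcal L(s)\le-(1-C\delta)\mathcal R(s,t)-c\delta\int_s^t\langle r^4\rangle\,d\tau .
$$
We choose $\delta$ so small that $C\delta\le1$ as well. ∎

**Theorem 14** (Uniform decay). *Let $\gamma>1$ and let (A1)–(A2) hold. There is a constant $C=C(\gamma,M,\widehat U)$ such that, for a.e. $t>0$,*
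$$
\|U(t)-\widehat U\|_{L^2(\mathbb T)}\le\frac{C}{1+t},\qquad
\int_t^\infty\|U(\tau)-\widehat U\|_{L^4(\mathbb T)}^4\,d\tau\le\frac{C}{(1+t)^3}.
$$

*Proof.* By Lemma 4, there is a time $T$, independent of the solution, with $\mathcal H(T)\le h_0$. By (4.6) and Lemma 13, we have $\langle r^4\rangle\ge c\mathcal L^{4/3}$. Thus (5.1) shows that $\mathcal L$ is nonincreasing on $[T,\infty)$, with $\mathcal L'\le-c\mathcal L^{4/3}$ almost everywhere.

As long as $\mathcal L>0$, the function $\mathcal L^{-1/3}$ is nondecreasing, and its derivative is at least $c/3$ almost everywhere. Therefore
$$
\mathcal L(t)\le C(t-T)^{-3}\qquad\text{for }t>T .
$$
Since $\mathcal H$ is bounded, it follows that $\mathcal H(t)\le C(1+t)^{-2}$ for all $t>0$. This is the first estimate.

For $t\ge T$, inequality (5.1) gives $\int_t^\infty\langle r^4\rangle\,d\tau\le C\mathcal L(t)\le C(1+t)^{-3}$. For $t<T$, we use in addition that $r$ is bounded. ∎

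**Corollary 15.** *Let $U$ be an entropy solution with period $\ell$, values in $K$ and mean $\widehat U$ in the interior of $K$. There is a constant $C=C(\gamma,M,\widehat U)$ such that, for $1\le p\le2$ and a.e. $t>0$,*
$$
\Big(\frac1\ell\int_0^\ell|U(t,x)-\widehat U|^p\,dx\Big)^{1/p}\le\frac{C\ell}{\ell+t}.
$$

*Proof.* Apply Theorem 14 to $U(\ell t,\ell x)$ and use Hölder's inequality. ∎

In particular, vacuum occupies at most a fraction $C\ell^2/t^2$ of each period at time $t$.

## 6. Optimality and General Systems

### 6.1. Optimality of the rate

**Proposition 16** (Lower bound). *There is $c>0$ such that, for every sufficiently large $t_*$, some solution satisfying (A1)–(A2) is smooth near the time $t_*$ and satisfies*
$$
\|U(t_*)-\widehat U\|_{L^1(\mathbb T)}\ge c/t_* .
$$

*Proof.* Consider the initial data $w=w_*+\varepsilon\sin2\pi x$ and $z=z_*$. For small $\varepsilon$, the implicit function theorem provides $(w_*,z_*)$ near $(\widehat w,\widehat z)$ such that the mean is $\widehat U$.

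These data generate a simple wave, in which $z\equiv z_*$ and $\partial_tw+\lambda_+(w,z_*)\partial_xw=0$. Since $\partial_w\lambda_+\equiv A$, the wave is smooth for $t<1/(2\pi A\varepsilon)$. During this time, $r\le C\varepsilon$ and $\mathcal H(t)=\mathcal H(0)\ge c\varepsilon^2$. Hence
$$
\langle r\rangle\ge\langle r^2\rangle/\sup r\ge c\varepsilon .
$$
We take $\varepsilon=1/(4\pi At_*)$ and continue the solution from the time $3t_*/2$ by Theorem 2(a). ∎

### 6.2. Genuinely nonlinear systems

Consider a smooth system $\partial_tU+\partial_xf(U)=0$ of two conservation laws on a compact set of states $K$. We assume the following.

**(B1)** Riemann invariants $(w,z)$ map $K$ diffeomorphically onto a closed rectangle. On $K$, the corresponding speeds satisfy $\lambda_+\ne\lambda_-$, $\partial_w\lambda_+>0$ and $\partial_z\lambda_->0$.

**(B2)** There is a smooth entropy $E$ with positive definite Hessian on a convex neighborhood of $K$.

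The signs in (B1) can be arranged for any genuinely nonlinear system by changing the signs of $w$ and $z$. An entropy solution is now a weak solution with values in $K$ that satisfies the entropy inequality for every smooth pair on $K$ with $\nabla^2\eta\ge0$.

**Theorem 17** (Decay for general systems). *Under (B1)–(B2), the estimates of Theorem 14 hold for every periodic entropy solution whose mean $\widehat U$ lies in the interior of $K$. The constant depends only on the system, $K$ and $\widehat U$.*

*Proof.* We call all smooth entropy pairs on $K$ admissible. Lemma 3 holds, because $CE\pm\eta$ has a nonnegative Hessian for large $C$. The compactness statement of Theorem 2(b) holds under (B1)–(B2) by DiPerna's theorem [7]. This gives Lemma 4.

In the variables $\phi=q-\lambda_+\eta$ and $\zeta=q-\lambda_-\eta$, equations (3.2) read
$$
\phi_w=-(\partial_w\lambda_+)\eta,\qquad \zeta_z=-(\partial_z\lambda_-)\eta,\qquad \eta=\frac{\zeta-\phi}{\lambda_+-\lambda_-}. \tag{6.1}
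$$
With $\phi$ given on $\{w=\widehat w\}$ and $\zeta$ given on $\{z=\widehat z\}$, this Goursat problem is a linear Volterra system. It has a unique smooth solution, whose supremum norm is bounded by a constant times those of the data and of any source terms. In particular, $\eta$ can be prescribed on the two lines [5, Chapter 12]. This provides the entropies needed in Section 4.3. Lemmas 7–9 then hold with unchanged proofs.

It remains to prove Lemma 10, for which we use the expansions of Lax [16] with an imaginary parameter. Let $\omega(w)$ be smooth and real, and let it vanish on an interval around $\widehat w$. Solve (6.1) with $\phi(\widehat w,z)=0$ and $\zeta(w,\widehat z)=\omega(w)e^{ikw}$. By uniqueness, the solution vanishes on the corresponding strip around $w=\widehat w$. Its real and imaginary parts are therefore flat.

Define real functions $\phi_j,\zeta_j$ and $\eta_j=(\zeta_j-\phi_j)/(\lambda_+-\lambda_-)$ by
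$$
\phi_0=0,\qquad \phi_{j+1}=-\partial_w\phi_j-(\partial_w\lambda_+)\eta_j,\qquad \partial_z\zeta_j=-(\partial_z\lambda_-)\eta_j ,
$$
with $\zeta_0=\omega$ and $\zeta_1=\zeta_2=0$ on $\{z=\widehat z\}$. All of them vanish on the strip, and $\eta_0$ is $\omega(w)$ times a function without zeros.

The sums $e^{ikw}\sum_{j=0}^2(ik)^{-j}(\phi_j,\zeta_j)$ take the prescribed data and satisfy (6.1) up to $O(k^{-2})$. Hence they differ from the solution by $O(k^{-2})$. It follows that
$$
k\,\Delta[\operatorname{Re}\eta,\operatorname{Im}\eta]=k\operatorname{Im}(\overline\eta\,\phi)=(\partial_w\lambda_+)\,\eta_0^2+O(k^{-1})
$$
uniformly on $K$.

We add the analogous form for $z$ and choose the two cutoff functions so that they have no common zero on $K'$. The resulting flat forms vanish on a fixed neighborhood of $\widehat U$. As $k\to\infty$, they converge uniformly to a nonnegative continuous function that is positive on $K'$. Multiplying by a large constant and then taking $k$ large proves Lemma 10.

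Lemma 11 follows as before, with the vacuum step omitted. Theorem 12, Lemma 13 and Theorem 14 follow with unchanged proofs. ∎

## 7. Discussion

We have shown that the Glimm–Lax rate $1/t$ holds in $L^2$ for all bounded periodic entropy solutions of the isentropic Euler equations. The proof uses only the entropy inequalities. It therefore applies regardless of how a solution was constructed, and it does not require uniqueness.

The result has two limitations. First, the constant is not explicit, because the time needed to reach small relative energy comes from the compactness argument in Lemma 4. Second, we control integral norms only. We do not prove decay of the total variation or of the supremum norm, and we do not show that vacuum disappears in finite time.

The argument relies on the large family of entropies available for two conservation laws. The same statement should not be expected for the full Euler system, for which Temple and Young [22] construct periodic solutions that do not decay. A natural next question is whether entropy stable numerical schemes admit a discrete version of $\mathcal G$, in the spirit of [2], with a decay rate that is independent of the mesh.
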